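# A linear parameterized reduction from Clique to Biclique

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic reduction that maps an $n$-vertex graph $G$ and an integer $k$, in time $f(k)n^{O(1)}$, to a bipartite graph that contains $K_{k,k}$ if and only if $G$ contains $K_k$. This answers a question of Lin. The best previous reductions increased the parameter to $\Theta(k^2)$ with randomness, and factorially without it. The same construction shows that approximating balanced Biclique within any constant factor is W[1]-hard. It also shows that the Parameterized Inapproximability Hypothesis excludes every constant-factor FPT approximation for Densest $k$-Subgraph. The proof uses the method of interpolation and dimension counting that Verbeken applied to explicit Ramsey graphs.

## 1. Introduction

The $k$-Biclique problem asks whether a graph contains $K_{k,k}$ as a subgraph. If the vertices are coloured and a solution must use every colour, the problem is easily seen to be as hard as $k$-Clique. The difficulty is to remove the colours, because a biclique can hide inside two colour classes.

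### 1.1 Previous results

Lin [9] proved that $k$-Biclique is W[1]-hard. His deterministic reduction from $k$-Clique produces the parameter $(k+6)!+1$, and his randomized reduction produces $\Theta(k^2)$. An $n^{\Omega(k)}$ lower bound for Clique therefore gave only $n^{\Omega(\log k/\log\log k)}$ for Biclique. If the bound for Clique also held for randomized algorithms, it gave $n^{\Omega(\sqrt k)}$.

Lin asked whether the exponent can be made linear, by a reduction with parameter $O(k)$ [9, §1.1]. The survey [5] also records this gap, and notes that even a deterministic proof of the $\sqrt k$ bound was missing.

Stronger conclusions were known under other hypotheses.

- Under Gap-ETH, Chalermsook et al. [4] excluded FPT approximation of Biclique within $o(k)$, and of Densest $k$-Subgraph within $k^{o(1)}$. Their time bound for Biclique also has a square root in the exponent.
- Under the Strongish Planted Clique Hypothesis, an average-case assumption, Manurangsi, Rubinstein and Schramm [13] obtained $n^{\Omega(k)}$ for Biclique, even for constant-factor approximation. They also excluded $o(k)$-approximation of Densest $k$-Subgraph in FPT time.

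Under $\mathrm{FPT}\ne\mathrm{W}[1]$, gaps were known for one-sided Biclique [9], for Clique [10], and through Clique for multicoloured Biclique [11]. To my knowledge, no constant gap was known for uncoloured balanced Biclique. The Parameterized Inapproximability Hypothesis (PIH) was not known to imply hardness of approximation for Densest $k$-Subgraph [5].

ETH, and with it Gap-ETH, was reported to be false in October 2026; see [14, 15]. The reported algorithms are not known to solve Clique in time $f(k)n^{o(k)}$. None of our results uses ETH.

### 1.2 New results

Throughout, $f$ denotes a computable function, not always the same one. All reductions are deterministic and many-one.

**Theorem 1.** There are an absolute constant $C$ and an algorithm that, given an $n$-vertex graph $G$ and an integer $k$, outputs in time $f(k)n^C$ a bipartite graph $G'$ with
$$K_k\subseteq G\iff K_{k,k}\subseteq G'.$$
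Consequently, $k$-Biclique has an $f(k)n^{o(k)}$-time algorithm if and only if $k$-Clique has one.

For example, Szeider's $k\times k$ Clique Hypothesis excludes such an algorithm for Clique (see [15, §1.1]). It now excludes one for Biclique as well.

**Theorem 2.** For every constant $\varepsilon\in(0,1]$, it is W[1]-hard to distinguish bipartite graphs that contain $K_{k,k}$ from those that contain no $K_{t,t}$ with $t=\lceil\varepsilon k\rceil$.

Let $\mathrm{Gap\text{-}2CSP}_\delta$ be the problem of distinguishing satisfiable 2-CSP instances from those in which every assignment violates at least a $\delta$ fraction of the constraints. The parameter is the number of variables, the alphabet is part of the input, and each pair of variables carries at most one constraint. PIH [12] asserts that this problem is not fixed-parameter tractable for some $\delta>0$.

**Theorem 3.** For all constants $\delta,\varepsilon\in(0,1)$, $\mathrm{Gap\text{-}2CSP}_\delta$ has an FPT reduction to the problem of distinguishing graphs that contain $K_{k,k}$ from graphs in which every $2k$ vertices span at most $\varepsilon k^2$ edges. Hence PIH excludes every constant-factor FPT approximation for Densest $k$-Subgraph.

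All three theorems follow from one statement about removing colours. A *$k$-coloured bipartite graph* $B$ has sides $L_1\sqcup\dots\sqcup L_k$ and $R_1\sqcup\dots\sqcup R_k$, with all classes nonempty. A subset of one side is *rainbow* if its vertices have distinct colours. A subgraph is rainbow if both of its sides are. Let $\operatorname{val}(B)$ be the largest number of edges in a rainbow subgraph.

**Theorem 4 (colour removal).** For every $\varepsilon\in(0,1]$ there are a constant $C$ and an algorithm with the following behaviour. Given a $k$-coloured bipartite graph $B$ on $n$ vertices with $k\ge C$, it outputs in time $f(k)n^C$ a bipartite graph $B'$ such that:

- **(a)** If $B$ contains a rainbow $K_{k,k}$, then $B'$ contains $K_{k,k}$.
- **(b)** If $\varepsilon k\le t\le k$ and $B'$ contains $K_{t,t}$, then $B$ contains a rainbow $K_{t,t}$.
- **(c)** Any sets $X,Y$ on opposite sides of $B'$ with $|X|,|Y|\le k$ span at most $\varepsilon k^2+C\operatorname{val}(B)$ edges.

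The constant $C$ is very large, and we give no explicit bound on $f$.

### 1.3 Method

The main tool comes from Verbeken [17, §§4–5]. Take polynomials that interpolate arbitrary values at any bounded set of distinct points. If a forbidden configuration imposes more conditions on the coefficients than it has degrees of freedom, then the coefficients admitting it lie on a hypersurface. An equation for that hypersurface can be computed before the field is chosen, and then avoided. This is a deterministic form of the random algebraic method of Bukh and Bukh–Conlon [2, 3]. It suits parameterized reductions because the search costs $f(k)$, whereas inspecting all configurations would cost $n^{\Theta(k)}$.

As in [9], we compose the input with a gadget that does not depend on its edges. As in [4], the vertices of the gadget are partial assignments.

The new feature is that polynomial equations are *shared* between edges. In a consistent rainbow biclique, each variable occurs in $r$ vertices on each side, and each edge equation serves $d^2$ edges. A biclique concentrated on few colours has at most $2r$ times as many degrees of freedom, but about $d^2$ times as many distinct equations. With $d^2\gg r$, the first system can be underdetermined while the second is overdetermined.

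Two further arguments are needed. Lemma 6 shows that the underdetermined system has a solution over the finite field itself. Lemma 8 shows that vertices of one colour cannot share many equations.

## 2. Results used

We use basic dimension theory of varieties and the following published theorems.

**(T1) Spreading out** [6, Théorème 9.7.7]. Let $W\to\mathbb A^P$ be a morphism of finite type over $\mathbb F_2$ whose generic fibre is geometrically irreducible. Then all fibres over some nonempty open subset are nonempty and geometrically irreducible.

**(T2) Lang–Weil** [8]. Let a nonempty, geometrically irreducible affine algebraic set be defined over $\mathbb F_q$. It has an $\mathbb F_q$-point once $q$ exceeds a bound depending only on the number of variables and on the number and degrees of the equations.

**(T3) Ax** [1]. It is decidable whether a given first-order sentence in the language of rings holds in all finite fields.

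**(T4) Lin** [10]. It is W[1]-hard to distinguish graphs with a clique of size $\kappa$ from graphs with no clique of size at least $\kappa/2$.

**(T5) Rao** [16]. If a projection game has value at most $1-\delta$, then its $s$-fold parallel repetition has value at most $\exp(-\Omega(\delta^2s))$, independently of the alphabet size.

(T4) is used only for Theorem 2, and (T5) only for Theorem 3.

We also use two elementary facts.

- Polynomials of degree less than $t$ take arbitrary prescribed values at any $t$ distinct points of an affine space. To isolate one point, multiply $t-1$ affine forms.
- A uniformly random $b$-element subset misses a fixed subset of density $p$ with probability at most $\exp(-pb)$.

## 3. The gadget

### 3.1 Parameters

Fix $\varepsilon\in(0,1]$ and put $\theta=\varepsilon^2/160$. For an integer $m$, set
$$d=m^2,\qquad r=m^3,\qquad \gamma=\frac1{16r},\qquad \Delta=4d,\qquad \eta=m^{-1/2}.$$
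Since $1/\gamma$ is polynomial in $m$, we can fix $m=m(\varepsilon)$ so large that
$$m\ge\frac{64}{\theta},\qquad \exp\Big(-\frac{\eta m}2\Big)<\frac{\gamma^2}{4},\qquad 2\eta\log_2\frac4\gamma\le\theta^2,\qquad \exp\Big(-\frac{\theta m}8\Big)<\gamma. \tag{1}$$

For $k\ge r$ put
$$N=\binom kr,\qquad M=\binom{k-1}{r-1}=\frac{rN}{k},\qquad D=\binom{k-1}{d-1}=\frac dk\binom kd,$$
$$c=\Big\lfloor\frac M{8r}\Big\rfloor,\qquad w=\Big\lfloor\frac{N}{4\binom kd^2}\Big\rfloor .$$
Because $r>2d$, there is a constant $k_0\ge\max(r,\Delta/\theta)$ such that $c,w\ge1$ for all $k\ge k_0$. Assume $k\ge k_0$ from now on. Using $x/2\le\lfloor x\rfloor\le x$ for $x\ge1$, we obtain
$$c\ge\gamma M,\qquad wD^2\ge\frac{mM}{8k},\qquad 3ck+w\binom kd^2\le\frac58N. \tag{2}$$

### 3.2 Views and equations

Let $F$ be a finite field of characteristic two. There is one variable $\xi_u$ for each $r$-subset $u$ of $[k]$. For $I\subseteq[k]$, let $\Omega_I$ be the family of $r$-subsets containing $I$. Write $\Omega_i=\Omega_{\{i\}}$, so that $|\Omega_i|=M$.

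A *view of colour $i$* is a vector $x\in F^{\Omega_i}$. If $i\in I$, then $\Omega_I\subseteq\Omega_i$, and $x|_I$ denotes the restriction of $x$ to $\Omega_I$. We use the same notation for restrictions of $\xi\in F^N$.

Consider the following maps.

- For each $i\in[k]$, two affine maps $\ell_i,\lambda_i:F^{\Omega_i}\to F^c$.
- For each $i\in[k]$, a polynomial map $g_i:F^{\Omega_i}\to F^c$ of degree at most $k$.
- For each ordered pair $(I,J)$ of $d$-subsets of $[k]$, a polynomial map $h_{I,J}:F^{\Omega_I}\times F^{\Omega_J}\to F^w$ of degree at most $k^2$.

Every monomial of the allowed degree, in every output coordinate of every map, has its own coefficient. Collect all coefficients into a vector $a\in F^P$. The number $P$ depends only on $k$ and $\varepsilon$.

Put
$$V_i=\{x\in F^{\Omega_i}:\ \ell_i(x)=0,\ g_i(x)=0\}.$$
The *gadget* $\Gamma_a$ is a bipartite graph. Each side is a copy of $V_1\sqcup\dots\sqcup V_k$. A left vertex $x\in V_i$ is adjacent to a right vertex $y\in V_j$ when both of the following hold:
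$$x|_{\{i,j\}}=y|_{\{i,j\}}, \tag{3}$$
$$h_{I,J}(x|_I,y|_J)=0\quad\text{for all $d$-sets } I\ni i\text{ and } J\ni j. \tag{4}$$
For $i=j$, condition (3) says $x=y$. The maps $\lambda_i$ will later assign input vertices to gadget vertices.

Call the quadruples $(I,J,x|_I,y|_J)$ in (4) the *tests* of the pair $(x,y)$. For a set $T$ of views of one colour, write $T_u=\{x_u:x\in T\}$.

**Definition.** A coefficient vector $a$ is *admissible* if it has the following four properties.

- **(P1)** Distinct elements of $V_i$ differ in more than $c$ coordinates.
- **(P2)** Every $T\subseteq V_i$ with $|T|\le k$ satisfies $\sum_{u\in\Omega_i}|T_u|\ge c|T|$.
- **(P3)** For all sets $X$ of left vertices and $Y$ of right vertices with $|X|,|Y|\le k$, the edges between $X$ and $Y$ have at most $2kM/w$ distinct tests in total.
- **(P4)** There is $\xi\in F^N$ such that, for all $i,I,J$,
$$\ell_i(\xi|_{\{i\}})=g_i(\xi|_{\{i\}})=\lambda_i(\xi|_{\{i\}})=0,\qquad h_{I,J}(\xi|_I,\xi|_J)=0. \tag{5}$$

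## 4. Choosing the coefficients

**Lemma 5.** There is a nonzero polynomial $Q_1\in\mathbb F_2[a]$ such that, over every finite field of characteristic two, $Q_1(a)\ne0$ implies (P1), (P2) and (P3).

*Proof.* Property (P1) holds if every $c\times c$ minor of the linear part of every $\ell_i$ is nonzero. Each such minor is a nonzero polynomial in $a$.

For the other two properties, work over $\overline{\mathbb F}_2$ and use the count from [17, Lemma 4.2]. Suppose a constructible family of configurations has dimension at most $z$, and each configuration imposes more than $z$ independent linear conditions on $a$. The set of pairs (configuration, $a$) satisfying these conditions then has dimension less than $P$. Its projection to $\mathbb A^P$ lies in the zero set of a nonzero polynomial. The product of the Galois conjugates of that polynomial has coefficients in $\mathbb F_2$.

It therefore suffices to cover all violations of (P2) and (P3) by finitely many such families.

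For (P2), fix $i$ and $t\le k$. For each $u\in\Omega_i$ fix a partition of $[t]$, and suppose the total number of parts is $z<ct$. Consider tuples $(x^1,\dots,x^t)$ of distinct views in which $s\mapsto x^s_u$ is constant on each part of the partition for $u$. This family has dimension at most $z$. By interpolation, the equations $g_i(x^s)=0$ are $ct>z$ independent linear conditions on $a$. Every violation of (P2) belongs to one of these families.

For (P3), fix the sizes of $X$ and $Y$, the colours of their members, and the set of pairs required to be edges. Consider tuples of views for which these pairs have more than $2kM/w$ distinct tests. This family is constructible and has dimension at most $2kM$. For each $(I,J)$ there are at most $k^2$ tests. By interpolation, each distinct test contributes $w$ independent conditions on $a$. There are therefore more than $2kM$ independent conditions.

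Let $Q_1$ be the product of all the polynomials obtained. ∎

**Lemma 6.** There is a nonzero polynomial $Q_2\in\mathbb F_2[a]$ such that, over every finite field of characteristic two, $Q_2(a)\ne0$ implies (P4).

*Proof.* The system (5) has $\nu=3ck+w\binom kd^2$ scalar equations in $N$ variables. Equation $s$ has a *scope* $S_s$, which is $\Omega_i$ or $\Omega_I\cup\Omega_J$. It has its own block of coefficients and involves only the variables in its scope. Its monomials include $1$ and each of those variables.

*Step 1: every nonempty set $E$ of equations satisfies*
$$\Big|\bigcup_{s\in E}S_s\Big|>|E|. \tag{6}$$
Let each equation from $\ell_i$, $g_i$ or $\lambda_i$ spread one unit of weight evenly over $\Omega_i$. Let each equation from $h_{I,J}$ spread one unit evenly over $\Omega_I$. By symmetry under permutations of $[k]$, every variable receives total weight $\nu/N$. This is at most $5/8$ by (2). The weight from $E$ lies in the union of its scopes, which proves (6).

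*Step 2: the variety of pairs of solutions is irreducible.* Let
$$W=\{(a,\xi):\xi\text{ solves (5)}\},\qquad W_2=W\times_{\mathbb A^P}W=\{(a,\xi,\xi'):\xi,\xi'\text{ solve (5)}\}.$$
Solving for the constant coefficients shows that $W\cong\mathbb A^{P+N-\nu}$.

For a pair $(\xi,\xi')$, let $E$ be the set of equations on whose scopes $\xi$ and $\xi'$ agree. An equation in $E$ imposes one linear condition on its coefficient block. Any other equation imposes two independent conditions. So the pair imposes exactly $2\nu-|E|$ conditions on $a$.

The part of $W_2$ with $E=\varnothing$ is thus a vector bundle over a nonempty open subset of $\mathbb A^{2N}$. It is irreducible of dimension $P+2N-2\nu$. By (6), the part with a given $E\ne\varnothing$ has dimension at most
$$\Big(2N-\Big|\bigcup_{s\in E}S_s\Big|\Big)+\big(P-2\nu+|E|\big)<P+2N-2\nu .$$
But $W_2$ is cut out by $2\nu$ equations in $\mathbb A^{P+2N}$, so each of its components has dimension at least $P+2N-2\nu$. Hence $W_2$ is irreducible of exactly that dimension.

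*Step 3: the generic fibre of $W\to\mathbb A^P$ is geometrically irreducible.* This use of the fibre square is familiar from proofs of Bertini's theorem; compare [7].

Suppose the closure of the image of $W$ has dimension $P-b$. Every nonempty fibre then has dimension at least $N-\nu+b$. Applying this to the surjection $W_2\to W$ gives $\dim W_2\ge P+2N-2\nu+b$. So $b=0$, and the map is dominant.

Let $K=\mathbb F_2(a)$, and let $K_W$ be the function field of $W$. If the generic fibre were not geometrically irreducible, then $K_W$ would contain a finite separable extension $K'\ne K$ of $K$. The ring $K'\otimes_KK'$, and hence $K_W\otimes_KK_W$, would have an idempotent other than $0$ and $1$. This is impossible, because $K_W\otimes_KK_W$ is a localization of the coordinate ring of the irreducible scheme $W_2$.

*Step 4: rational points.* By (T1), there is a nonzero $Q'\in\mathbb F_2[a]$ such that the solution set of (5) is nonempty and geometrically irreducible whenever $Q'(a)\ne0$. By (T2), it then has an $F$-point provided $|F|\ge q_0(k)$.

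Let $Q_2$ be $Q'$ times the product of $a_1^q-a_1$ over all powers of two $q$ with $2\le q<q_0(k)$. Over these smaller fields $Q_2$ vanishes everywhere, so the assertion holds for them too. ∎

**Proposition 7.** From $k$ one can compute a nonzero $Q\in\mathbb F_2[a]$ such that, over every finite field of characteristic two, every $a$ with $Q(a)\ne0$ is admissible.

*Proof.* For fixed $k$, each of (P1)–(P4) quantifies over a bounded number of field elements and tests a Boolean combination of polynomial equations. So admissibility is a first-order formula that can be written down from $k$.

Enumerate the nonzero polynomials $Q\in\mathbb F_2[a]$. For each, use (T3) to decide whether
$$1+1=0\ \Longrightarrow\ \forall a\,\big(Q(a)\ne0\Rightarrow a\text{ is admissible}\big)$$
holds in all finite fields. The search terminates, since $Q_1Q_2$ passes. ∎

## 5. Dense subgraphs of the gadget

In this section $a$ is admissible.

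### 5.1 Views of one colour rarely collide

Fix a colour $i$, and let $I$ be a uniformly random $d$-subset of $[k]$ containing $i$. For $x\in T\subseteq V_i$ define
$$p_T(x)=\Pr_I\big[\,x'|_I=x|_I\text{ for some }x'\in T\setminus\{x\}\,\big],\qquad \sigma(T)=\sum_{x\in T}p_T(x).$$

**Lemma 8.** If $T\subseteq V_i$ and $|T|\le k$, then $\sigma(T)\le\theta^2|T|$.

*Proof.* Say that $I$ *crosses* a subset $A\subseteq T$ if $x|_I=x'|_I$ for some $x\in A$ and $x'\in T\setminus A$.

*Claim.* If $|T|\ge2$, then some nonempty $A\subseteq T$ with $|A|\le\min(|T|/2,\,2/\gamma)$ is crossed with probability at most $\eta$.

Suppose not. Draw $m$ independent copies $I_1,\dots,I_m$ of $I$. Start from the empty graph on $T$. At step $s$, join all pairs of views that have the same restriction to $\Omega_{I_s}$. Call a connected component *small* if its size is at most $\min(|T|/2,2/\gamma)$. Let $Z_s$ be the number of small components after step $s$, so that $Z_0=|T|$.

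Conditionally on the past, each small component is joined to another component with probability greater than $\eta$. Every newly formed small component contains at least two old small components. So the number of small components falls by at least half the number that are joined. By (1),
$$\mathbb E Z_m\le(1-\eta/2)^m|T|<\frac{\gamma^2}{4}|T|. \tag{7}$$

The union of $I_1,\dots,I_m$ has at most $md=r$ elements. Extend it to a uniformly random $r$-set $u$. By symmetry, $u$ is uniform on $\Omega_i$. Since $u\in\Omega_{I_s}$ for every $s$, the coordinate $x_u$ is constant on each final component. Thus $|T_u|$ is at most the number of components.

If $|T|\ge4/\gamma$, then at most $\gamma|T|/2$ components are not small. By (7), $\mathbb E|T_u|<\gamma|T|$. This contradicts (P2), since $c\ge\gamma M$.

If $|T|<4/\gamma$, then at most one component is not small. Hence
$$\Pr\big[|T_u|\ge2\big]\le\mathbb EZ_m<\gamma .$$
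This contradicts (P1), and the claim is proved.

We now show by induction on $|T|\ge1$ that
$$\sigma(T)\le2\eta|T|\log_2\min(|T|,4/\gamma). \tag{8}$$
This is clear for $|T|=1$. Otherwise take $A$ from the claim.

For a given $I$, count the views that collide with another view of $T$, but with none in their own part, $A$ or $T\setminus A$. There are none unless $I$ crosses $A$. At most $|A|$ of them lie in $A$. Those in $T\setminus A$ have pairwise distinct restrictions, each of which occurs in $A$, so there are at most $|A|$ of them as well. Therefore
$$\sigma(T)\le\sigma(A)+2\eta|A|+\sigma(T\setminus A).$$
By induction, the first two terms sum to at most $2\eta|A|\log_2(2|A|)$. Moreover $2|A|\le\min(|T|,4/\gamma)$. Applying the induction hypothesis to $T\setminus A$ gives (8). The lemma follows from (8) and (1). ∎

### 5.2 Repeated colours support few edges

Let $X$ be a set of left vertices and $Y$ a set of right vertices of $\Gamma_a$, with $|X|,|Y|\le k$. Write $X_i$ for the vertices of colour $i$ in $X$. Call the colour $i$, and the vertices of $X_i$, *heavy* if $|X_i|>\Delta$, and *light* otherwise. Make the same definitions in $Y$. Each side has at most $k/\Delta$ heavy colours.

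**Lemma 9.** At most $40\theta k^2$ edges between $X$ and $Y$ have a heavy end.

*Proof.* Call $x\in X_i$ *typical* if $p_{X_i}(x)\le\theta$, and likewise in $Y$. By Lemma 8, each side has at most $\theta k$ atypical vertices. They meet at most $2\theta k^2$ edges. From now on we count only edges with two typical ends.

*Edges from a heavy $x\in X$ to a light $y\in Y$.* Let $x$ have colour $i$. Call a colour $j\ne i$ *ambiguous for $x$* if some other $x'\in X_i$ satisfies $x'|_{\{i,j\}}=x|_{\{i,j\}}$. If a $d$-set $I\ni i$ contains such a $j$, then $x'|_I=x|_I$.

Let $p$ be the fraction of colours $j\ne i$ that are ambiguous for $x$. Since $x$ is typical,
$$1-\theta\le\exp(-p(d-1)),\qquad\text{so}\qquad p\le\frac{2\theta}{d-1}\le\frac{4\theta}d .$$
Hence the number of light vertices of $Y$ whose colour is $i$, or is ambiguous for $x$, is at most
$$\Delta\Big(1+\frac{4\theta k}d\Big)=\Delta+16\theta k\le17\theta k.$$
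Summing over $x$, these vertices account for at most $17\theta k^2$ edges.

For each remaining edge $xy$, condition (3) shows that $x$ is determined by $y$ and the colour of $x$. There are at most $k\cdot k/\Delta\le\theta k^2$ such edges.

This case therefore contributes at most $18\theta k^2$ edges. The case with the two sides exchanged has the same bound.

*Edges with two heavy ends.* Let $x\in X_i$ be heavy and typical. Call a $d$-set $I\ni i$ *private for $x$* if both of the following hold:

- $I$ contains no heavy colour of $X$ other than $i$;
- no other $x'\in X_i$ has $x'|_I=x|_I$.

A random $I\ni i$ fails the first condition with probability at most $(d-1)/\Delta\le1/4$. It fails the second with probability at most $\theta$. So $x$ has at least $D/2$ private sets.

The map $(x,I)\mapsto(I,x|_I)$ is injective on pairs in which $I$ is private for $x$. Indeed, $I$ determines the colour of $x$, and the restriction then determines $x$. The same statements hold in $Y$.

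Thus $e$ edges with heavy, typical ends have at least $eD^2/4$ distinct tests. By (P3), (2) and (1),
$$e\le\frac{8kM}{wD^2}\le\frac{64k^2}{m}\le\theta k^2 .$$

The total is at most $(2+18+18+1)\theta k^2$. ∎

**Lemma 10.** If $\varepsilon k\le t\le k$, then every $K_{t,t}$ in $\Gamma_a$ is rainbow.

*Proof.* Let its sides be $X$ and $Y$. Each heavy vertex meets $t$ edges, and $40\theta k^2\le t^2/4$. By Lemma 9, at least $t/2$ vertices of $X$ are light. Hence the set $U$ of colours occurring in $X$ has size at least $t/(2\Delta)\ge\theta k/\Delta$.

Suppose $y,y'\in Y$ both have colour $j$. By (3), they agree at every $u\in\Omega_j$ that meets $U$. If $j\in U$, this already gives $y=y'$. Otherwise, the fraction of $u\in\Omega_j$ that miss $U$ is at most
$$\exp\Big(-\frac{\theta(r-1)}\Delta\Big)\le\exp\Big(-\frac{\theta m}8\Big)<\gamma .$$
Then $y=y'$ by (P1). So $Y$ is rainbow, and the same argument applies to $X$. ∎

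## 6. Proof of Theorem 4

**Construction.** Compute $Q$ by Proposition 7. Let $q\ge2$ be the least power of two with $q>2\deg Q$ and $q^c\ge n^2$, and construct $F=\mathbb F_q$. Since $M/c\le16r$,
$$q^M\le(4\deg Q+2)^M\,n^{32r}. \tag{9}$$
Fix a set $H\subseteq F$ with $|H|=2\deg Q+1$. For each $i$, fix a surjection $\tau_i:F^c\to L_i\times R_i$.

For each $a\in H^P$ with $Q(a)\ne0$, form $\Gamma_a$ and map its vertices to $B$ as follows.

- A left vertex $x\in V_i$ goes to the first component of $\tau_i(\lambda_i(x))$.
- A right vertex $y\in V_j$ goes to the second component of $\tau_j(\lambda_j(y))$.

Let $B_a$ be the subgraph of $\Gamma_a$ that keeps an edge exactly when its image is an edge of $B$. Output the disjoint union $B'$ of the graphs $B_a$.

The number of vectors $a$ depends only on $k$. By (9), we can list all views and test all pairs in time $f(k)n^{O(r)}$. Here $r$ depends only on $\varepsilon$.

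The map $B_a\to B$ preserves sides, colours and edges. In particular, it maps every rainbow subgraph injectively onto a rainbow subgraph of $B$.

**Proof of (a).** Let the pairs $(v_i,v_i')\in L_i\times R_i$ form a rainbow $K_{k,k}$. Choose $z_i\in F^c$ with $\tau_i(z_i)=(v_i,v'_i)$. Let $z\in F^P$ have the entries of $z_i$ in the positions of the constant coefficients of $\lambda_i$, and zeros elsewhere.

The polynomial $Q(a)Q(a-z)$ is nonzero and has degree less than $|H|$. So it is nonzero at some $a\in H^P$. For this $a$, the graph $B_a$ occurs in $B'$, and $a-z$ is admissible.

Apply (P4) to $a-z$. In terms of the maps with coefficient vector $a$, we obtain $\xi\in F^N$ with $\lambda_i(\xi|_{\{i\}})=z_i$ for all $i$, while all the other equations of (5) hold. Take the views $\xi|_{\{1\}},\dots,\xi|_{\{k\}}$ on both sides. They form a $K_{k,k}$ in $\Gamma_a$, and this biclique maps onto the given one in $B$. Hence it lies in $B_a$.

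**Proof of (b).** A $K_{t,t}$ in $B'$ is connected, so it lies in a single $B_a\subseteq\Gamma_a$. By Lemma 10 it is rainbow. Its image is a rainbow $K_{t,t}$ in $B$.

**Proof of (c).** Let $X^a,Y^a$ be the parts of $X,Y$ in $B_a$. The parts with $|X^a|\le\varepsilon k/2$ together span at most $\varepsilon k^2/2$ edges. There are at most $2/\varepsilon$ other parts.

In each of those, apply Lemma 9 to $X^a,Y^a$. The light vertices on either side split into at most $\Delta$ rainbow sets. So the part spans at most $40\theta k^2+\Delta^2\operatorname{val}(B)$ edges. The total is at most
$$\frac{\varepsilon k^2}2+\frac2\varepsilon\Big(40\theta k^2+\Delta^2\operatorname{val}(B)\Big)=\varepsilon k^2+\frac{2\Delta^2}{\varepsilon}\operatorname{val}(B).$$

Finally, take $C$ larger than $k_0$, than $2\Delta^2/\varepsilon$, and than the exponent of $n$ in the running time. ∎

## 7. Proofs of Theorems 1–3

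### Proof of Theorem 1

Take $\varepsilon=1$ in Theorem 4. If $k$ is below its constant, solve the instance by brute force and output $K_{k,k}$ or an edgeless graph.

Otherwise, let $L_i$ and $R_i$ be copies of $V(G)$. Join $v\in L_i$ to $v'\in R_j$ if $i=j$ and $v=v'$, or if $i\ne j$ and $vv'\in E(G)$. The resulting graph $B$ has a rainbow $K_{k,k}$ exactly when $G$ has a $k$-clique. By (a) and (b), the graph $G'=B'$ is as required.

An $f(k)n^{o(k)}$ algorithm for Biclique now gives one for Clique, because $C$ is an absolute constant.

For the converse, we use the standard reduction from $k$-Biclique to $2k$-Clique. On $V(G)\times[2k]$, join $(v,i)$ to $(v',j)$ for $i<j$ when $v\ne v'$ and, in the case $i\le k<j$, also $vv'\in E(G)$. This graph has a $2k$-clique exactly when $G$ contains $K_{k,k}$. ∎

### Proof of Theorem 2

Let $(G,\kappa)$ be an instance of the problem in (T4). Choose a constant $s\ge1$ with $\varepsilon^{1/s}\ge3/4$. Use the $k=\kappa^s$ tuples in $[\kappa]^s$ as colours. Instances with bounded $k$ are solved by brute force.

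On each side of $B$, a vertex of colour $(i_1,\dots,i_s)$ is a map $\{i_1,\dots,i_s\}\to V(G)$. Join a left map $\varphi$ to a right map $\psi$ when, for all $i$ and $j$ in their respective domains,

- $\varphi(i)=\psi(j)$ if $i=j$, and
- $\varphi(i)\psi(j)\in E(G)$ if $i\ne j$.

A $\kappa$-clique in $G$ gives a rainbow $K_{k,k}$ in $B$.

Conversely, suppose $B$ has a rainbow $K_{t,t}$ with $t\ge\varepsilon\kappa^s$. The colours on each side involve at least $t^{1/s}\ge3\kappa/4$ indices. So at least $\kappa/2$ indices occur on both sides. Each of these indices receives a single value from all the maps defined on it, and distinct indices receive adjacent values. Thus $G$ has a clique of size at least $\kappa/2$.

Theorem 4(a) and (b) complete the reduction. ∎

### Proof of Theorem 3

Let $C$ be the constant of Theorem 4 for $\varepsilon/4$. Choose $\alpha$, the reciprocal of a positive integer, with $2C\alpha\le\varepsilon/4$. Put $\rho=\alpha^2/4$.

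First reduce the soundness of the CSP. Pass to its constraint–variable game. This is a projection game with value $1$ in the yes case and at most $1-\delta/2$ in the no case. By (T5), a constant number of parallel repetitions gives a 2-CSP that is either satisfiable or has value less than $\alpha^3/4$.

Let this CSP have $\kappa$ variables, alphabet $\Sigma$, and a list of $k$ constraints, each on two distinct variables. By repeating the list, we may assume $k\ge\max(\kappa,C)$. The number $k$ is bounded by a computable function of the original parameter.

Encode $\Sigma$ injectively by Reed–Solomon codewords of length $k$ and degree at most $\rho k$. A field $F'$ of size at most $2k|\Sigma|^{1/(\rho k)}$ suffices. Define a $k$-coloured bipartite graph $B$ as follows.

- $L_i$ consists of the assignments to the two variables of constraint $i$.
- $R_j=(F')^\kappa$, with one entry for each variable. Its size is at most $(2k)^k|\Sigma|^{1/\rho}$.
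- Join $x\in L_i$ to $y\in R_j$ if $x$ satisfies constraint $i$ and, for both of its variables $v$, the $j$th symbol of the encoding of $x(v)$ equals $y_v$.

A satisfying assignment gives a rainbow $K_{k,k}$ in $B$.

Now suppose $\operatorname{val}(B)\ge2\alpha k^2$. Take a rainbow subgraph with at least that many edges and with one vertex of every colour on each side. Its right vertices define a word in $(F')^k$ for each variable.

Fewer than $2/\alpha$ codewords agree with any given word in at least $\alpha k$ positions. Otherwise, since two codewords agree in at most $\rho k$ positions, the agreement sets of $2/\alpha$ of them would cover at least
$$2k-\binom{2/\alpha}{2}\rho k>k$$
positions.

Assign to each variable, independently, a uniformly random value from its list of such codewords. Use an arbitrary value if the list is empty. At least $\alpha k$ left vertices of the subgraph have degree at least $\alpha k$. Each of them satisfies its constraint and uses listed values for both variables. So the expected fraction of satisfied constraints is at least $\alpha(\alpha/2)^2=\alpha^3/4$.

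Hence $\operatorname{val}(B)<2\alpha k^2$ in the no case. Apply Theorem 4. In the yes case, $B'$ contains $K_{k,k}$. In the no case, take any $2k$ vertices of $B'$. One side contains at most $k$ of them, and those on the other side split into two sets of size at most $k$. By (c), they span at most
$$2\Big(\frac{\varepsilon k^2}4+2C\alpha k^2\Big)\le\varepsilon k^2$$
edges. ∎
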